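# Thompson's group V is not quasi-isometric to F or T

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Thompson's group $V$ does not coarsely embed into $F$ or $T$, so it is quasi-isometric to neither. The groups are distinguished by their separation profiles, which we compute: $N/\log N$ for $F$ and $T$, and $N\log\log N/\log N$ for $V$. We also prove that $V$ has no quasi-isometric embedding into $L^1$, that $T$ embeds quasi-isometrically into $F$, and that Brin's group $2V$ does not coarsely embed into $V$.

## 1. Introduction

Fossas and Nguyen [FN] realize $T\rtimes\mathbb Z/2$ as the automorphism group of a cell complex. One of their motivations is to find good geometric models for $T$ and $V$, following Farley's proper actions on CAT(0) cube complexes [Fa]. Behind this lies a basic question: do Thompson's groups $F<T<V$ have the same large-scale geometry?

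**Previous results.** To our knowledge, no two of these groups had been distinguished up to quasi-isometry. All three have type $F_\infty$ [Bro], infinite asymptotic dimension and linear divergence [GS], and all three embed coarsely into Hilbert space [Fa]. All three are nonamenable; for $F$ this is a recent theorem of OpenAI (see [KL]). The Dehn functions of $F$ and $T$ are quadratic [Gu, Mi], and that of $V$ lies between $n^2$ and $n^6$ [Lo].

Word length is comparable to the number of carets in $F$ and $T$ [BCS, BCST], whereas in $V$ it can be larger by a logarithmic factor [Bi]. This shows that Farley's action of $V$ has distorted orbits, but it is not a quasi-isometry invariant.

**New results.** A map between finitely generated groups is *regular* if it is Lipschitz and its fibres have bounded cardinality. Subgroup inclusions, quasi-isometries and coarse embeddings are regular.

**Theorem A.** *There is no regular map from $V$, or even from its subgroup the Houghton group $H_3$, to $T$ or to $F$. In particular, $V$ is quasi-isometric to neither $T$ nor $F$.*

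For a finite graph $Y$, let $h(Y)=\min|\partial A|/|A|$, where $0<|A|\le|Y|/2$ and $\partial A$ is the edge boundary. The *separation profile* $\operatorname{sep}_G(N)$ of [BST] can be defined, up to equivalence, as the maximum of $|Y|h(Y)$ over subgraphs of a Cayley graph of $G$ with at most $N$ vertices [Hu]. Here $f\lesssim g$ means $f(N)\le Cg(CN+C)+C$, and $\simeq$ is the associated equivalence. The profile is monotone under regular maps; see [HMT1, Theorem 1 and §1.2].

**Theorem B.**
$$\operatorname{sep}_F(N)\simeq\operatorname{sep}_T(N)\simeq\frac N{\log N},\qquad \operatorname{sep}_V(N)\simeq\frac{N\log\log N}{\log N}.$$

The logarithmic loss in Farley's model of $V$ turns out to be unavoidable.

**Theorem C.** *The least distortion with which the ball of radius $R\ge2$ in $V$ embeds into $L^1$ is comparable to $\log R$. In particular, $V$ does not embed quasi-isometrically into the 1-skeleton of any CAT(0) cube complex, even an infinite-dimensional one.*

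**Theorem D.** *There is no regular map from $2V$ to $V$. Hence $V$ is not quasi-isometric to any Brin–Thompson group $nV$ with $n\ge2$.*

Previously it was known that $2V$ is not a subgroup of $V$; see [MB].

**Theorem E.** *$T$ embeds quasi-isometrically into $F$.*

Together these results determine all coarse embeddings among the four groups:
$$F\equiv T\;<\;V\;<\;2V .$$
We do not decide whether $F$ and $T$ are quasi-isometric. By Theorem E, no invariant that is monotone under quasi-isometric embeddings can separate them.

**Method.** A certain random shuffle of $n$ cards has a spectral gap independent of $n$ and has word length $O(n)$ in $V$. So every Lipschitz map from $V$ to $L^1$ sends $n!/2$ points into a ball of radius $O(n)$. The wall metric of $T$ has only exponential growth and cannot accommodate this.

Spectral gaps as obstructions to $L^1$ embeddings go back to [LLR], and Kassabov's expanders [Ka] suggested using symmetric groups. The shuffle is the swap-or-not shuffle of Hoang, Morris and Rogaway [HMR]. We perform it with three stacks. Two would not suffice, because $H_2$ embeds bi-Lipschitzly into $L^1$ (see [Kr]).

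Throughout, $d(g,h)=|g^{-1}h|$ is a word metric, and $c,C$ are positive constants that may change from line to line. Expectations over finite sets use independent uniform variables unless another law is specified.

## 2. The wall metric

This section recalls Farley's wall structure. See [CFP] for background.

Let $\mathfrak C=\{0,1\}^{\mathbb N}$, ordered lexicographically. For a finite word $w$, put $\iota_w(x)=wx$ and $[w]=\iota_w(\mathfrak C)$. Call the maps $\iota_w$ *standard*.

A *chart* is an injective map $\psi:\mathfrak C\to\mathfrak C$ such that $\psi_w:=\psi\circ\iota_w$ is standard for all sufficiently long $w$. The $\psi_w$ are its *descendants*, and $\psi_0,\psi_1$ are its *children*. If two charts $\phi,\psi$ have disjoint images, $\langle\phi,\psi\rangle$ denotes the chart with these children.

The group $V$ consists of the surjective charts. Its subgroups $F$ and $T$ preserve the linear and the cyclic order, respectively.

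For $g\in V$, let $S(g)$ be its set of descendants. The number $\kappa(g)$ of nonstandard descendants is the number of carets in each tree of the reduced diagram of $g$. Thus $\kappa(g)=\kappa(g^{-1})$. Since $S(hg)=hS(g)$, we have
$$\delta(g,h):=\kappa(g^{-1}h)=|S(g)\setminus S(h)|=\tfrac12|S(g)\triangle S(h)|.$$
So $\delta$ is a left-invariant metric that embeds isometrically into $\ell^1$, and $\delta\le Cd$.

An element with $\kappa=k$ is determined by two trees, each chosen in at most $4^k$ ways, and a permutation of $k+1$ leaves. In $T$ this permutation is a cyclic shift. Hence, for $k\ge1$, the $\delta$-balls satisfy
$$|B_\delta^T(k)|\le C^k,\qquad |B_\delta^V(k)|\le(Ck)^k. \tag{1}$$

For Theorems C, D and E we also use the estimates of [BCS, BCST, Bi]:
$$d\le C\delta\ \text{ on $F$ and on $T$},\qquad d\le C\delta\log(1+\delta)\ \text{ on }V. \tag{2}$$

## 3. A uniform spectral gap

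A *matching* is a set of pairwise disjoint transpositions.

**Lemma 1.** *Let $n\ge2$. Partition the transpositions of $\operatorname{Sym}(n)$ into $r\le n$ matchings $M_u$, possibly empty, and let $A_u=\langle M_u\rangle$. Choose $u$ uniformly, and then $s\in A_u$ uniformly. For every $f:\operatorname{Sym}(n)\to L^1$,*
$$\mathbb E_{\gamma,\gamma'}\|f(\gamma)-f(\gamma')\|\le4\,\mathbb E_{\gamma,s}\|f(\gamma)-f(\gamma s)\|.$$
*The inequality holds with $8$ in place of $4$ if, given $u$, the element $s\in A_u$ has any law with $\mathbb E\chi(s)\le\frac12$ for every nontrivial character $\chi$ of $A_u$.*

The proof uses Frobenius's content formula, as in [DS]. A related estimate for products of disjoint 3-cycles appears in [TS, §4.1].

*Proof.* Let $\rho$ be the irreducible unitary representation attached to a partition $\lambda$ with $\lambda_1=n-k$, where $k\ge1$. Set
$$X_u=\sum_{\tau\in M_u}\frac{1-\rho(\tau)}2 .$$
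This is a sum of commuting orthogonal projections. Its kernel is the space of $A_u$-fixed vectors. Let $P_u$ be the orthogonal projection onto that kernel.

By Young's rule, $\rho$ occurs in the permutation representation on ordered $k$-tuples of distinct points. At most $k$ members of $M_u$ move a given tuple, and the others fix its entire $A_u$-orbit pointwise. Thus $\|X_u\|\le k$, and so
$$X_u\le k(1-P_u).$$

By Frobenius's formula, the sum of all transpositions acts as the scalar
$$\sum_{(i,j)\in\lambda}(j-i)\le\sum_i\frac{\lambda_i(\lambda_i-1)}2\le\frac{n(n-k-1)}2 .$$
There are $n(n-1)/2$ transpositions, so $\sum_uX_u\ge nk/4$. Therefore
$$1-\mathbb E\rho(s)=\frac1r\sum_u(1-P_u)\ge\frac14 .$$

This holds in every nontrivial irreducible representation. Applying it to the right regular representation gives, for every real function $f$,
$$\mathbb E|f(\gamma)-f(\gamma')|^2\le4\,\mathbb E|f(\gamma)-f(\gamma s)|^2 .$$
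For indicator functions the squares can be omitted. Integrating over the level sets of a real function, and then over the measure space underlying $L^1$, proves the first claim.

For the second claim, decompose $\rho|_{A_u}$ into characters. This gives $1-\mathbb E[\rho(s)\mid u]\ge\frac12(1-P_u)$, and the same argument applies. ∎

## 4. Shuffling with three stacks

Put $p_0=0$, $p_1=10$ and $p_2=11$. Regard the cylinders $[p_a1^i0]$, for $i\ge0$, as the positions of *stack $a$*, with position $0$ on top.

For $a\ne b$, define $t_{ab}\in V$ by
$$p_a0x\mapsto p_b0x,\qquad p_a1x\mapsto p_ax,\qquad p_bx\mapsto p_b1x,$$
and by the identity elsewhere. It transfers the top card of stack $a$ to stack $b$. One further generator interchanges $[00]$ and $[100]$, and so swaps the top cards of stacks $0$ and $1$.

These elements generate a group that acts faithfully on the positions. It is the Houghton group $H_3$, which Röver [Rö] showed to be a subgroup of $V$. We include its generators in our generating set for $V$.

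Let $\operatorname{Sym}(n)<H_3$ permute positions $0,\dots,n-1$ of stack $0$. Use the matchings
$$M_u=\{(x\ y):x\ne y,\ x+y\equiv u \bmod n\},\qquad 0\le u<n .$$

**Lemma 2.** *Every element of every $A_u$ has length at most $7n$ in $H_3$.*

*Proof.* The matching $M_u$ consists of the mirror-image pairs in the two intervals $[0,u]$ and $[u+1,n-1]$. Let $[p,q]$ be one of these intervals, and let $j$ be its number of pairs. We swap any prescribed set of these pairs as follows.

1. Transfer $p+j$ cards from stack $0$ to stack $1$. If the interval has a middle card, transfer it to stack $2$. The innermost pair is now on top of stacks $0$ and $1$.
2. Repeat $j$ times: swap these two top cards if prescribed, then transfer both to stack $2$.
3. Undo all the transfers in reverse order, omitting the swaps.

Steps 1 and 2 use $q+1+j\le3n/2$ transfers and at most $n/2$ swaps. So each interval costs at most $7n/2$. ∎

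Lemmas 1 and 2 give the key inequality.

**Proposition 3.** *If $f:\operatorname{Sym}(n)\to L^1$ is $K$-Lipschitz for the metric induced from $H_3$, or for that induced from $V$, then*
$$\mathbb E\|f(\gamma)-f(\gamma')\|\le28Kn .$$

**Proof of Theorem A.** Since $F<T$ and $H_3<V$, it suffices to exclude a regular map $\varphi:H_3\to T$. Compose $\varphi$ with the isometric embedding of $(T,\delta)$ into $\ell^1$. By Proposition 3, some $\gamma\in\operatorname{Sym}(n)$ satisfies
$$\mathbb E_{\gamma'}\,\delta(\varphi(\gamma),\varphi(\gamma'))\le Cn .$$
By Markov's inequality, at least half of $\operatorname{Sym}(n)$ maps into a $\delta$-ball of radius $2Cn$. The fibres of $\varphi$ are bounded, so (1) gives $n!\le C^n$. This fails for large $n$. ∎

**Proof of Theorem C.** On the ball of radius $R$, estimate (2) gives $c\delta\le d\le C\delta\log R$. This proves the upper bound.

For the lower bound, take $R$ large and $n=\lfloor\sqrt{R/7}\rfloor$. Every transposition has length at most $7n$, so the ball contains $\operatorname{Sym}(n)$. Word balls in $V$ grow at most exponentially, so
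$$\mathbb E\,d(\gamma,\gamma')\ge c\log(n!)\ge cn\log n .$$
By Proposition 3, a noncontracting map of the ball into $L^1$ has Lipschitz constant at least $c\log n\ge c\log R$.

Finally, the vertex set of a CAT(0) cube complex embeds isometrically into $\ell^1$ by means of its hyperplanes. A quasi-isometric embedding $V\to\ell^1$ becomes bi-Lipschitz after adding the coordinate $g\mapsto\mathbf 1_{\{g\}}\in\ell^1(V)$, so none exists. ∎

## 5. Separation profiles: proof of Theorem B

### Upper bounds

Let $Y$ be a finite subgraph of a Cayley graph of $T$ or $V$. Every $f:Y\to\ell^1$ satisfies
$$h(Y)\,\mathbb E\|f(y)-f(y')\|\le\frac2{|Y|}\sum_{\{v,w\}\in E(Y)}\|f(v)-f(w)\| .$$
For indicator functions this follows from the definition of $h$. The general case follows by integrating level sets and summing coordinates.

Since edges have bounded $\delta$-length, we get $h(Y)\,\mathbb E\delta(y,y')\le C$. For large $|Y|$, estimate (1) shows that $\mathbb E\delta(y,y')$ is at least $c\log|Y|$ in $T$, and at least $c\log|Y|/\log\log|Y|$ in $V$. The upper bounds for $T$ and $V$ follow, and so does the one for $F<T$.

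### Lower bounds

We use a variant of the cube-connected cycles network. The resulting bound for $F$ and $T$ is essentially the known lamplighter bound [HMT2].

Let $\Gamma=\operatorname{Sym}(n)$, $L=7n$ and $2n\le m\le4n$. To each $\omega\in\{0,1\}^m$ assign $s_\omega\in\Gamma$ as follows. The first $\lceil\log_2n\rceil$ bits give an integer, whose residue modulo $n$ is $u$. The next $|M_u|$ bits select an element $s_\omega\in A_u$.

Each $u$ has probability at least $1/(2n)$. So Lemma 1 gives, for real functions $\phi$,
$$\mathbb E|\phi(\gamma)-\phi(\gamma')|\le8\,\mathbb E|\phi(\gamma)-\phi(\gamma s_\omega)|. \tag{3}$$

Let $Y$ have vertex set $\Gamma\times\{0,1\}^m\times\{0,\dots,2L-1\}$ and two kinds of edges:

- the edges of the paths $(\gamma,\omega,0),(\gamma,\omega,1),\dots,(\gamma,\omega,2L-1),(\gamma s_\omega,\omega,0)$;
- for $1\le i\le m$, an edge from $(\gamma,\omega,i)$ to $(\gamma,\omega\oplus e_i,i)$, flipping bit $i$.

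**Embedding $Y$.** By Lemma 2, write $s_\omega$ as a word of length $L$, padded with identities. Let $s_\omega^{(j)}$ be its prefix of length $j$. Let $(\omega,i)\in\mathbb Z\wr\mathbb Z$ have lamp values $\omega$ on $\{1,\dots,m\}$ and cursor at $i$. Map
$$(\gamma,\omega,i)\mapsto
\begin{cases}
\big(\gamma,\ (\omega,i),\ 0\big),& i\le L,\\
\big(\gamma s_\omega^{(i-L)},\ (\omega,2L-i),\ 1\big),& i>L .
\end{cases}$$
This is an injection into $V\times(\mathbb Z\wr\mathbb Z)\times\mathbb Z$, with Lipschitz constant independent of $n$ and $m$. This group embeds in $V$, because $\mathbb Z\wr\mathbb Z<F$ and $V\times V<V$. Thus all the graphs $Y$ are subgraphs of one Cayley graph of $V$.

**Expansion of $Y$.** Let $f=\mathbf 1_A$ with $|A|\le|Y|/2$. Put $Z=|\Gamma|2^m$ and $\varepsilon=|\partial A|/Z$. The $Z$ defining paths are edge-disjoint, so for every $i$,
$$\mathbb E|f(\gamma,\omega,i)-f(\gamma,\omega,0)|\le\varepsilon,\qquad
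\mathbb E|f(\gamma s_\omega,\omega,0)-f(\gamma,\omega,0)|\le\varepsilon. \tag{4}$$

Join $(\gamma,\omega,0)$ to $(\gamma,\omega',m)$ by increasing $i$ and correcting the bits in order. For random $\gamma,\omega,\omega'$, this path uses each edge with probability at most $1/Z$. Together with (4), this gives
$$\mathbb E|f(\gamma,\omega,0)-f(\gamma,\omega',0)|\le2\varepsilon .$$
Hence $\phi(\gamma)=\mathbb E_\omega f(\gamma,\omega,0)$ satisfies $\mathbb E|f(\gamma,\omega,0)-\phi(\gamma)|\le2\varepsilon$.

The pair $(\gamma s_\omega,\omega)$ is also uniformly distributed, so (4) yields $\mathbb E|\phi(\gamma)-\phi(\gamma s_\omega)|\le5\varepsilon$. By (3) and (4),
$$\frac{|A|}{|Y|}\le\mathbb E|f(y)-f(y')|\le3\varepsilon+40\varepsilon+3\varepsilon .$$
Since $|Y|=2LZ$, we conclude that $h(Y)\ge1/(92L)\ge c/n$.

**Choice of size.** We have $|Y|=14n\cdot n!\cdot2^m$. For fixed $n$ these sizes form a geometric progression of ratio $2$. For large $n$, the ranges for $n$ and $n+1$ overlap. So for every large $N$ we can arrange $N/2\le|Y|\le N$. Then $n\le C\log N/\log\log N$, which gives the lower bound for $V$.

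For $F$ and $T$, repeat the construction with $\Gamma$ trivial. The graph now lies in $(\mathbb Z\wr\mathbb Z)\times\mathbb Z<F$ and has $14n\cdot2^m$ vertices. It still satisfies $h(Y)\ge c/n$, and now $n\le C\log N$. ∎

## 6. The group 2V: proof of Theorem D

Brin's finitely generated group $2V$ [Bri] acts on $\mathfrak C^2$. It contains $V$, acting on the first coordinate, and the baker's map $\eta(ax,y)=(x,ay)$, where $a\in\{0,1\}$. It is a subgroup of $nV$ for $n\ge2$.

A *gate* applies a permutation of $\{0,1\}^3$ to three specified letters of the first coordinate. Conjugation by powers of $\eta$ moves a gate from the first three letters to any three consecutive letters. Adjacent letters can be exchanged by such gates. Hence every gate on the first $\ell$ letters has length $O(\ell^2)$.

**A shuffle with small circuits.** Let $k\ge3$ and $\Gamma=\operatorname{Sym}(\mathbb F_2^k)$. Use the $2^k-1$ matchings $M_u=\{(x\ \ x+u)\}$, for $u\ne0$. Each $A_u$ is conjugate to $A_{e_1}$ by a product of $O(k)$ elementary linear maps. The elements of $A_{e_1}$ are the maps
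$$s_f:\ x_1\leftarrow x_1+f(x_2,\dots,x_k),$$
where $f$ is a Boolean function.

We choose $f$ from a small-bias family in the sense of [NN]. Take a power of two $q$ with $2k\le q<4k$. For random $a,b_2,\dots,b_k\in\mathbb F_q$, put
$$f(x_2,\dots,x_k)=\operatorname{Tr}_{\mathbb F_q/\mathbb F_2}\Big(a\prod_{i\ge2:\,x_i=1}b_i\Big).$$

A nontrivial character of $A_{e_1}$ has the form $s_f\mapsto(-1)^{\sum_{x\in X}f(x)}$, where $X\subset\mathbb F_2^{k-1}$ is nonempty. Averaging over $a$ shows that its mean is the probability that
$$\sum_{x\in X}\ \prod_{i:\,x_i=1}b_i=0 .$$
The left side is a nonzero polynomial of degree less than $k$. By the Schwartz–Zippel lemma, the probability is at most $k/q\le\frac12$. After conjugating this law into each $A_u$, the second part of Lemma 1 applies.

Each such $f$ is computed by $k-1$ conditional multiplications and a trace, and each of these operations has a table with $O(k)$ entries. So $f$ has a Boolean circuit with $m=k^{O(1)}$ two-input gates. By padding, take $m$ independent of $f$.

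**Realizing the shuffle.** Write the first $k+m+1$ letters as $(x,z,t)$, where $z$ has $m$ letters and $t$ is one letter. Embed $\Gamma$ in $2V$ by letting it permute $x$ when $z=0$ and act trivially otherwise. We use standard devices of reversible computation [Be, Ba].

Let $U$ be the product of $m$ gates, the $j$th of which adds the value of the $j$th circuit gate to $z_j$. Applying $U$, then $t\leftarrow t+z_m$, then $U^{-1}$, gives a map
$$P:\ t\leftarrow t+\tilde f(x_2,\dots,x_k,z),\qquad\text{with }\tilde f(\,\cdot\,,0)=f .$$

Let $Q$ be the map $x_1\leftarrow x_1+t\,\mathbf 1_{z=0}$. After a permutation of letters, $Q$ interchanges $[0^m10]$ and $[0^m11]$. By (2), it has length $k^{O(1)}$.

The product $(PQ)^2$ restores $t$ and adds $f\,\mathbf 1_{z=0}$ to $x_1$. It is therefore exactly the embedded element $s_f$. Consequently every step of our shuffle has length $k^{O(1)}$ in $2V$.

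**Conclusion.** Suppose $\varphi:2V\to V$ is regular. As in the proof of Theorem A, it maps half of $\Gamma$ into a $\delta$-ball of radius $k^{O(1)}$. By (1), this forces $(2^k)!\le\exp(k^{O(1)})$, which fails for large $k$. ∎

## 7. Embedding T into F: proof of Theorem E

The set $T\setminus F$ is coarsely dense in $T$. By (2), it suffices to construct $\Phi:T\setminus F\to F$ with
$$\delta(g,h)-2\le\delta(\Phi g,\Phi h)\le5\delta(g,h)+3. \tag{5}$$
We cut the circle at $0$, which splits one branch of the tree $S(g)$ into two. We insert padding so that both new branches keep the length of the original.

### Construction

Use binary expansions to describe images of charts by subsets of $[0,1]$. Call a chart *straight* if it is increasing and covers an interval. Its *split point* is the common endpoint of the intervals covered by its children.

For $g\in T\setminus F$, each chart in $S(g)$ either is straight or *wraps*: it covers first $[x,1]$ and then $[0,z]$, with $0<z\le x<1$. Since $g^{-1}(0)$ is dyadic, the wrapping charts form a finite chain $\sigma^1,\dots,\sigma^\ell=g$, each a child of the next.

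For a finite or infinite word $w$, let $\hat w$ be $01$ followed by $w$ with every letter doubled. Put $K=\{\hat x:x\in\mathfrak C\}$. If $y\in(0,1)$ is the midpoint of the dyadic interval with address $w$, set
$$\alpha_y=\iota_{\hat w01},\qquad\beta_y=\iota_{\hat w10}.$$
The images of the *padding charts* $\alpha_y,\beta_y,\iota_{00},\iota_1$ partition $\mathfrak C\setminus K$.

For a straight chart $\psi$ with split point $y$, define $\theta\psi$ recursively by
$$\theta\iota_w=\iota_{\hat w},\qquad
\theta\psi=\big\langle\langle\theta(\psi_0),\alpha_y\rangle,\langle\beta_y,\theta(\psi_1)\rangle\big\rangle .$$
The two rules agree on standard charts. By induction, $\theta\psi$ is straight and sends the letter-doubling of $x$ to $\widehat{\psi(x)}$. In particular, $\theta$ is injective, and both endpoints of the image of $\theta\psi$ lie in $K$.

To a wrapping chart $\sigma$ covering $[x,1]\cup[0,z]$, we attach a quadruple $(A,a,b,B)$ of straight charts, by recursion along the chain.

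1. If both children of $\sigma$ are straight, take
$$\big(\langle\iota_{00},\theta(\sigma_1)\rangle,\ \ \alpha_z,\ \ \beta_x,\ \ \langle\theta(\sigma_0),\iota_1\rangle\big).$$
2. If $\sigma_0$ wraps, with quadruple $(A,a,b,B)$, and $\sigma_1$ covers $[y,z]$, take
$$\big(\langle A,\langle\langle a,\beta_y\rangle,\theta(\sigma_1)\rangle\rangle,\ \ \alpha_z,\ \ b_0,\ \ \langle b_1,B\rangle\big).$$
3. If $\sigma_1$ wraps, with quadruple $(A,a,b,B)$, and $\sigma_0$ covers $[x,y]$, take
$$\big(\langle A,a_0\rangle,\ \ a_1,\ \ \beta_x,\ \ \langle\langle\theta(\sigma_0),\langle\alpha_y,b\rangle\rangle,B\rangle\big).$$

By induction, $a$ is a descendant of $\alpha_z$, and $A,a$ consecutively cover the initial segment of $\mathfrak C$ that ends with the image of $\alpha_z$. Symmetrically, $b$ is a descendant of $\beta_x$, and $b,B$ consecutively cover the final segment that begins with the image of $\beta_x$.

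For $\sigma=g$ we have $x=z$. Its quadruple therefore defines an element
$$\Phi g=\big\langle\langle A,a\rangle,\langle b,B\rangle\big\rangle\in F .$$

### The upper bound in (5)

Let $\mathcal D$ be the set of all descendants of padding charts. The set $S(\Phi g)$ is obtained from $\mathcal D$ as follows.

- For each straight $\psi\in S(g)$, add $\theta\psi$ and its two children.
- For each wrapping $\sigma\in S(g)$, add the at most four charts formed by brackets in its rule. In rule 2 delete the split chart $b$, and in rule 3 delete $a$.
- Add $\Phi g$ and its two children.

No added chart belongs to $\mathcal D$. The changes made for $\psi$ or $\sigma$ depend only on that chart, and not on $g$.

So, apart from the last three charts, each member of $S(\Phi g)\setminus S(\Phi h)$ was either added for a member of $S(g)\setminus S(h)$ or deleted for a member of $S(h)\setminus S(g)$. This gives $\delta(\Phi g,\Phi h)\le5\delta(g,h)+3$.

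### The lower bound in (5)

In the list above, the only charts whose images have both endpoints in $K$ are the charts $\theta\psi$. Since $\theta$ is injective, every straight $\psi\in S(g)\setminus S(h)$ contributes the chart $\theta\psi$ to $S(\Phi g)\setminus S(\Phi h)$.

Now let $\tau^1,\dots,\tau^{\ell'}$ be the wrapping charts of $h$. The descendant of $A(\sigma^j)$ at address $0^j$ is $\iota_{00}$. In $\Phi h$, the chart $\iota_{00}$ has address $0^{\ell'+2}$. Hence $A(\sigma^j)\in S(\Phi h)$ forces $j\le\ell'+2$, and if $j\le\ell'$ it forces $A(\sigma^j)=A(\tau^j)$. The same holds for $B$, using $\iota_1$.

For given $j$, the pair $(A,B)$ determines $\sigma^j$. For $j=1$ this follows from the injectivity of $\theta$. For $j>1$, rule 2 was used exactly when the image of $A_1$ meets $K$. Once the rule is known, we recover the straight child by injectivity of $\theta$, and the wrapping child inductively from $(A_0,B_1)$.

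Consequently, if $\sigma^j\notin S(h)$ and $j\notin\{\ell'+1,\ell'+2\}$, then $A(\sigma^j)$ or $B(\sigma^j)$ lies in $S(\Phi g)\setminus S(\Phi h)$. All the charts contributed in this way are distinct. Thus $\delta(\Phi g,\Phi h)\ge\delta(g,h)-2$. ∎
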